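\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\rank}{rank}

\title{Solubility of Systems of Additive Forms over $p$-adic Fields with Large Residue Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that additive forms of degrees $k_1\ge\dots\ge k_R$ in more than $2(k_1+\dots+k_R)$ variables have a common nontrivial zero over $\mathbb{Q}_p$ whenever $p>k_1^4k_2^2\cdots k_R^2$. The number of variables is in general best possible. The cases of two forms and of equal degrees were previously known. For $R$ forms of equal degree $k$, we replace the condition $p>k^{2R+2}$ of Atkinson, Br\"udern and Cook by a condition polynomial in $k$ and $R$. For distinct degrees and $p>k_1^4$, we show that $2k_1+5(k_2+\dots+k_R)+1$ variables suffice.
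\end{abstract}

\section{Introduction}

Let $K$ be a finite extension of $\mathbb{Q}_p$ with residue field $\F_q$, and consider a system of \textit{additive forms}
\begin{equation}\label{eq}
f_j=a_{j1}x_1^{k_j}+a_{j2}x_2^{k_j}+\dots+a_{js}x_s^{k_j}\qquad(1\le j\le R)
\end{equation}
of degrees $k_1\ge\dots\ge k_R\ge1$. Write $\Gamma^*(k_1,\dots,k_R;K)$ for the least $s$ such that every such system with coefficients in $K$ has a nontrivial zero over $K$. Artin's conjecture would bound this number by $k_1^2+\dots+k_R^2+1$. For large $p$ one expects the much smaller bound
\begin{equation}\label{goal}
\Gamma^*(k_1,\dots,k_R;K)\le 2(k_1+\dots+k_R)+1,
\end{equation}
and the problem is to determine how large $p$ has to be.

Take $K=\mathbb{Q}_p$ for the moment. For forms of equal degree $k$, Atkinson and Cook \cite{AC} proved (\ref{goal}) when $R=2$ and $p>k^6$, and D\"orner \cite{Dorner} proved it for every $R$ and all sufficiently large $p$. Atkinson, Br\"udern and Cook \cite{ABC} then showed that $p>k^{2R+2}$ is enough. Meir lowered this to $p>3k^4$ for $R=2$ \cite{Meir1}. For general $R$ he obtained a condition polynomial in $R$, but at the price of $cRk$ variables with $c>2$ \cite{Meir2}. With the optimal number of variables, the known conditions grow exponentially with $R$.

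For unequal degrees, Wooley \cite{W3} proved (\ref{goal}) when $R=2$ and $p>k_1^4k_2^2$. The natural conjecture, which we understand to originate with Wooley, is that $p>k_1^4k_2^2\cdots k_R^2$ suffices in general. As far as we know, it has been open for three or more forms whose degrees are not all equal. Recently Knapp, Miranda and Rodrigues \cite{KMR} studied distinct degrees under the weaker hypothesis $p>k_1^4$. They obtained the bounds $2k_1+6k_2+1$ for two forms and $2k_1+14k_2+15k_3+1$ for three, along with a bound for any number of forms.

Here we prove the conjecture, remove the exponential dependence on $R$ for equal degrees, and improve both of the bounds just quoted.

\begin{theorem}\label{theo}
Suppose that $k_1\ge2$ and $p\nmid k_1\cdots k_R$.
\begin{enumerate}
\item If $q>k_1^4k_2^2\cdots k_R^2$, then (\ref{goal}) holds.
\item If $k_1=\dots=k_R=k$ and $q>(kR)^{10^6}$, then (\ref{goal}) holds.
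\item If the degrees are distinct and $q>k_1^4$, then
$$\Gamma^*(k_1,\dots,k_R;K)\le 2k_1+5(k_2+\dots+k_R)+1.$$
\end{enumerate}
In the first two cases (\ref{goal}) is an equality if $\gcd(k_j,q-1)>1$ for every $j$.
\end{theorem}

For $K=\mathbb{Q}_p$, the hypothesis $p\nmid k_1\cdots k_R$ follows from any of the three conditions on $q$. We have not optimized the exponent in the second part; as it stands, that part improves on \cite{ABC} for every $k$ once $R\ge2\cdot10^7$. It is deduced from the following result on power residues.

\begin{theorem}\label{pattern}
Let $\ell_1,\dots,\ell_N$ be nonzero, pairwise nonproportional linear forms on a vector space over $\F_q$, any $t$ of which span a space of dimension at least $t/2$. Let $k\ge1$, and suppose that $q\ge(16kN)^{10^5}$. Then for all $c_1,\dots,c_N\in\F_q^*$ there is a vector $x$ with $\ell_i(x)\in c_i(\F_q^*)^k$ for every $i$.
\end{theorem}

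An example at the end of the paper shows that the lower bound on $q$ in Theorem \ref{pattern} must grow at least like $\sqrt N$. We do not know whether the condition in the second part of Theorem \ref{theo} needs to depend on $R$.

\section{Preliminaries}

Let $\mathcal{O}$ be the ring of integers of $K$ and $\pi$ a uniformizer. We assume throughout that $p\nmid k_1\cdots k_R$. A zero of (\ref{eq}) is \textit{nonsingular} if the Jacobian matrix has rank $R$ there. When $k_1\ge2$, a nonsingular zero is necessarily nontrivial.

Consider a system (\ref{eq}) over $\F_q$. For $\lambda\in\F_q^R$ define
$$g_{\lambda,i}(x)=\sum_{j=1}^R\lambda_ja_{ji}x^{k_j},\qquad S(\lambda)=\{i: g_{\lambda,i}\text{ is not the zero polynomial}\}.$$
For $T\subseteq\{1,\dots,s\}$ let $\Lambda(T)=\{\lambda:S(\lambda)\subseteq T\}$. This vector space is the direct sum of subspaces $\Lambda_k(T)$, where $\Lambda_k(T)$ involves only the forms of degree $k$. Given an integer weight $w_k\ge2$ for each degree $k$, we call the system \textit{$w$-normalized} if
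$$|T|>\sum_k w_k\dim\Lambda_k(T)\qquad\text{whenever }\Lambda(T)\ne0 .$$
We say simply \textit{normalized} when every $w_k$ is 2. A $w$-normalized system is normalized, and its forms are linearly independent since $\Lambda(\emptyset)=0$. A normalized system remains normalized over every extension of $\F_q$. So does any \textit{subsystem}, by which we mean a linearly independent family of homogeneous linear combinations of the $f_j$.

The next lemma is a weighted form of the normalization of Davenport and Lewis \cite{DL}, which was adapted to unequal degrees by Wooley \cite{W1,W3}.

\begin{lemma}\label{norm}
Suppose that $k_1\ge2$ and $s>\sum_j w_{k_j}k_j$. If every $w$-normalized system (\ref{eq}) over $\F_q$ has a nonsingular zero, then $\Gamma^*(k_1,\dots,k_R;K)\le s$.
\end{lemma}
\begin{proof}
Take a system over $K$, and let $r_k$ be the number of its forms of degree $k$. The primitive vectors of $\mathcal{O}^s$ form a compact set, so a limit of systems with nontrivial zeros has a nontrivial zero. We may therefore assume that, for each $k$, all $r_k\times r_k$ minors of the coefficient matrix of the forms of degree $k$ are nonzero. Let $\mu_k$ be the average of their $\pi$-adic valuations, and put $\mu=\sum_kw_k\mu_k$.

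We may rescale the variables, and apply an invertible linear transformation to the forms of each degree. Among the systems over $\mathcal{O}$ obtained in this way, choose one with $\mu$ least. This is possible because the values of $\mu$ are nonnegative and have bounded denominators.

Suppose that the reduction modulo $\pi$ has $\Lambda(T)\neq0$, and let $d_k=\dim\Lambda_k(T)$. After a transformation in $\mathrm{GL}_{r_k}(\mathcal{O})$, there are $d_k$ forms of degree $k$ in which the coefficients of all variables outside $T$ are divisible by $\pi$. Replace $x_i$ by $\pi x_i$ for $i\in T$, and divide these forms by $\pi$. The new system is defined over $\mathcal{O}$, and $\mu$ has increased by
$$\sum_kw_k\left(\frac{kr_k|T|}{s}-d_k\right).$$
This quantity is nonnegative and $s>\sum_k w_kkr_k$, so $|T|>\sum_kw_kd_k$. The reduction is thus $w$-normalized, and its nonsingular zero lifts by Hensel's Lemma.
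\end{proof}

We need two standard facts about counting points. The first follows from the B\'ezout inequality (see \cite{Heintz,LR}), and the second from the Lang--Weil estimate \cite{LW}.

\begin{lemma}\label{count}
Let $X\subseteq\overline{\F}_q^{\,n}$ be the common zero set of polynomials over $\overline{\F}_q$ of positive degrees $d_1,\dots,d_m$, and let $e\ge0$.
\begin{enumerate}
\item If $\dim X\le e$, then $|X\cap\F_q^n|\le d_1\cdots d_m\,q^e$.
\item If $|X\cap\F_Q^n|=O(Q^e)$ as $Q$ runs over the powers of $q$, then $\dim X\le e$.
\end{enumerate}
\end{lemma}

Finally, fix a nontrivial additive character $\psi$ of $\F_q$, and set
$$W_i(\lambda)=\frac1q\sum_{x\in\F_q}\psi(g_{\lambda,i}(x)),\qquad \theta=\frac{k_1-1}{\sqrt q}.$$
We always have $|W_i(\lambda)|\le1$. For $i\in S(\lambda)$ the degree of $g_{\lambda,i}$ is prime to $p$, and Weil's bound \cite[Theorem 5.38]{LN} gives $|W_i(\lambda)|\le\theta$. By orthogonality, the number of zeros of (\ref{eq}) in $\F_q^s$ is at least
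\begin{equation}\label{zeros}
q^{s-R}(1-\mathcal{E}),\qquad\text{where }\ \mathcal{E}=\sum_{\lambda\ne0}\prod_{i=1}^s|W_i(\lambda)|.
\end{equation}

\section{General Lemmas}

In the remaining lemmas all systems are over $\F_q$. The use of matroids to select disjoint bases among the columns of an additive system goes back to Low, Pitman and Wolff \cite{LPW}. Mean values like the one below are studied in \cite{WM}.

\begin{lemma}\label{mean}
Suppose that (\ref{eq}) is normalized, and let $1\le i_0\le s$. Then there is a set $B$ of $2R$ indices, not containing $i_0$, such that
$$\sum_{\lambda\ne0}\prod_{i\in B}|W_i(\lambda)|\le k_1\cdots k_R-1.$$
\end{lemma}
\begin{proof}
For each index $i$ and degree $k$, let $v_{ik}\in\F_q^R$ have $j$th entry $a_{ji}$ if $k_j=k$, and $0$ otherwise. Then $i\notin S(\lambda)$ exactly when $\lambda$ is orthogonal to $v_{ik}$ for every $k$.

Consider the pairs $(i,k)$ with $i\ne i_0$. By the matroid union theorem, the sets of pairs whose vectors can be split into two linearly independent families are the independent sets of a matroid, in which a set $X$ has rank
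$$\min_{X'\subseteq X}\bigl(|X\setminus X'|+2\rank X'\bigr).$$
Here $\rank X'$ is the rank of the vectors indexed by $X'$. By the defect form of Rado's theorem, the largest size of an independent set with at most one pair for each $i$ is therefore
\begin{equation}\label{rado}
\min_{T}\ \min_{X'\subseteq X_T}\bigl(|T|+|X_T\setminus X'|+2\rank X'\bigr),
\end{equation}
where $T$ runs over sets of indices other than $i_0$, and $X_T$ consists of the pairs with $i\notin T$. (For both theorems see \cite[Chapter 11]{Oxley}.)

Given $T$ and $X'$, let $T'$ be the set of $i\ne i_0$ for which some pair $(i,k)$ is missing from $X'$. Then $|T'|\le|T|+|X_T\setminus X'|$. Every $\lambda$ orthogonal to the vectors of $X'$ lies in $\Lambda(T'\cup\{i_0\})$, so by normalization $|T'|\ge2(R-\rank X')$. Hence (\ref{rado}) is at least $2R$. We obtain disjoint sets $B_1,B_2$ of $R$ indices each, avoiding $i_0$, such that for each of them a suitable choice of one $v_{ik}$ per index is a basis of $\F_q^R$.

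For $T\subseteq B_1$ there are at most $q^{|T|}$ vectors $\lambda$ with $S(\lambda)\cap B_1=T$, because they are orthogonal to $R-|T|$ members of a basis. Thus
$$\sum_\lambda\prod_{i\in B_1}|W_i(\lambda)|^2\le\sum_{T\subseteq B_1}(q\theta^2)^{|T|}=\bigl(1+(k_1-1)^2\bigr)^R.$$
The left side is $q^{-R}$ times the number of solutions over $\F_q$ of
$$\sum_{i\in B_1}a_{ji}\bigl(x_i^{k_j}-y_i^{k_j}\bigr)=0\qquad(1\le j\le R).$$
The same estimate holds over every finite extension of $\F_q$. By the second part of Lemma \ref{count}, these equations define a set of dimension at most $R$. By the first part, the left side is then at most $k_1\cdots k_R$. The same is true for $B_2$. Remove the term $\lambda=0$ from both sums and apply the Cauchy--Schwarz inequality, with $B=B_1\cup B_2$.
\end{proof}

\begin{lemma}\label{sing}
Suppose that $\theta\le1$. Then the number of singular zeros of (\ref{eq}) in $\F_q^s$ is at most
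$$\frac{q^{s-R}}{q-1}\Biggl(\sum_{\lambda\ne0}q^{-|S(\lambda)|/2}\Biggr)\Biggl(\sum_{\mu\in\F_q^R}\theta^{|S(\mu)|}\Biggr).$$
\end{lemma}
\begin{proof}
At a singular zero $x$, at least $q-1$ nonzero vectors $\lambda$ satisfy $g'_{\lambda,i}(x_i)=0$ for all $i$. For fixed $\lambda$, the number of zeros satisfying these conditions is
$$q^{s-R}\sum_{\mu}\prod_{i=1}^s\Biggl(\frac1q\sum_{x:\ g'_{\lambda,i}(x)=0}\psi(g_{\mu,i}(x))\Biggr).$$
If $i\in S(\lambda)$, then $g'_{\lambda,i}$ is a nonzero polynomial, since $p$ divides none of the degrees. The $i$th factor then has absolute value at most $(k_1-1)/q=\theta q^{-1/2}$. If $i\notin S(\lambda)$, the factor is $W_i(\mu)$. The product is therefore bounded by $q^{-|S(\lambda)|/2}\theta^{|S(\lambda)\cup S(\mu)|}$, and the lemma follows.
\end{proof}

\section{Lemmas Regarding Forms of Differing Degrees}

Put $P=k_1\cdots k_R$ and $\sigma=\sum_j(k_j-1)$.

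\begin{lemma}\label{error}
Suppose that (\ref{eq}) is normalized. Then $\sqrt q\,\mathcal{E}\le k_1(P-1)-\sigma$.
\end{lemma}
\begin{proof}
Let $P_j=k_j\cdots k_R$ and $P_{R+1}=1$. We show by induction on $R$ that
\begin{equation}\label{ind}
\sqrt q\,\mathcal{E}\le\sum_{j=1}^R(k_j-1)(P_j-1),
\end{equation}
the case $R=0$ being trivial. Choose $i_0$ with $a_{1i_0}\ne0$. By Lemma \ref{mean}, the vectors $\lambda$ with $i_0\in S(\lambda)$ contribute at most $\theta(P_1-1)$ to $\mathcal{E}$. The other vectors form the space $\Lambda(\{1,\dots,s\}\setminus\{i_0\})$. It corresponds to a subsystem with fewer forms of degree $k_1$, whose degrees are thus a sublist of $k_2,\dots,k_R$. Deleting a degree from a list does not increase the right side of (\ref{ind}), so the induction is complete.

It remains to note that $(k_j-1)P_j=k_j(P_j-P_{j+1})\le k_1(P_j-P_{j+1})$, and to sum over $j$.
\end{proof}

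\begin{lemma}\label{first}
Suppose that (\ref{eq}) is normalized, $k_1\ge2$, and $q>k_1^2P^2$. Then (\ref{eq}) has a nonsingular zero.
\end{lemma}
\begin{proof}
By (\ref{zeros}) and Lemma \ref{error}, there are more than $\sigma q^{s-R-1/2}$ zeros.

Over an extension $\F_Q$, at most $Q^{(|T|-1)/2}$ nonzero vectors $\lambda$ have $S(\lambda)=T$, by normalization. Both sums in Lemma \ref{sing} therefore remain bounded as $Q$ grows. By Lemma \ref{count}, the singular zeros over $\overline{\F}_q$ form a set of dimension at most $s-R-1$.

Let $X$ be the set of all zeros over $\overline{\F}_q$. Each component of $X$ has dimension at least $s-R$. It therefore contains a nonsingular zero, and has dimension exactly $s-R$. Some $\overline{\F}_q$-linear combination $\Delta$ of the $R\times R$ minors of the Jacobian matrix then vanishes identically on no component of $X$. The form $\Delta$ has degree $\sigma$, and the singular zeros lie in $X\cap\{\Delta=0\}$, which has dimension at most $s-R-1$. By Lemma \ref{count}, the number of singular zeros in $\F_q^s$ is at most $P\sigma q^{s-R-1}<\sigma q^{s-R-1/2}$.
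\end{proof}

\begin{lemma}\label{third}
Suppose that the degrees are distinct, $k_1\ge2$, and $q>k_1^4$. Suppose that (\ref{eq}) is $w$-normalized, where $w_{k_1}=2$ and the other weights are $5$. Then (\ref{eq}) has a nonsingular zero.
\end{lemma}
\begin{proof}
Write $k=k_1$. Then $R\le k$ and $\theta<1/(k+1)$. For nonempty $J\subseteq\{1,\dots,R\}$ let $J'=J\setminus\{1\}$. Suppose that the nonzero entries of $\lambda$ are exactly those in $J$. Since the degrees are distinct, $S(\lambda)$ indexes all the variables occurring in the forms $f_j$, $j\in J$. Hence
$$|S(\lambda)|\ge2|J|+3|J'|+1.$$
By Lemma \ref{mean} applied to the subsystem indexed by $J$, these $\lambda$ contribute at most $\theta^{3|J'|+1}(\prod_{j\in J}k_j-1)$ to $\mathcal{E}$. Now
$$u:=\sum_{j\ge2}k_j\theta^3\le\frac{k(k-1)}{2(k+1)^3}<\frac1{2k+2}.$$
Treating $J=\{1\}$ separately, we find
$$\mathcal{E}\le\theta(k-1)+\theta(k+1)(u+u^2+\cdots)<\frac{k-1}{k+1}+\frac1{2k+1}<\frac{k}{k+1}.$$
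By (\ref{zeros}), there are more than $q^{s-R}/(k+1)$ zeros.

We have $q\theta^2=(k-1)^2$ and $q\theta^5<1/k$, and at most $q^{|J|}$ vectors belong to each $J$. The two sums in Lemma \ref{sing} are therefore at most
$$2q^{-1/2}(1+q^{-3/2})^{k-1}<3k^{-2}$$
and
$$1+\theta(1+q\theta^2)(1+q\theta^5)^{k-1}<1+3(k-1)<3k.$$
Since $q-1\ge k^4$, there are fewer than $9k^{-5}q^{s-R}$ singular zeros. Finally, $9k^{-5}<1/(k+1)$ for $k\ge2$.
\end{proof}

\section{Lemmas Regarding Character Sums}

Taking absolute values in (\ref{zeros}) loses a factor exponential in $R$. To avoid this loss we need multiplicative character sums in which the saving grows with the number of factors.

For a character $\chi$ of $\F_q^*$, set $\chi(0)=0$, and let $\cL_\chi$ be the corresponding Kummer sheaf on $\mathbb{G}_m$, extended by zero to the affine line. Cohomology is \'etale cohomology over $\overline{\F}_q$. We use Artin's vanishing theorem \cite[Expos\'e XIV]{SGA4}: a constructible sheaf on an affine variety of dimension $n$ has no cohomology in degrees above $n$. In particular, if $j$ is an affine open immersion of varieties of dimension $n$, then $R^aj_*=0$ for $a>n$.

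Let $Y$ be a vector space of dimension $\nu\ge1$. Let $u_i$, $i\in T$, be a finite family of nonzero linear forms spanning $Y^*$, and let $\chi_i$, $i\in T$, be characters of $\F_q^*$. A \textit{flat} is a nonzero subspace $Z\subseteq Y$ defined by the vanishing of some (possibly none) of the $u_i$. Its \textit{support} is $F(Z)=\{i:u_i|_Z\ne0\}$. We call $Z$ \textit{resonant} if $\prod_{i\in F(Z)}\chi_i=1$.

The case $h=0$ of the next lemma is a version of the nonresonance theorem of Cohen, Dimca and Orlik \cite{CDO}. The proof combines their method with an induction on flats.

\begin{lemma}\label{vanish}
Let $u_0$ be a nonzero linear form on $Y$. Suppose that $\prod_{i\in T}\chi_i\ne1$, or that $u_0$ is one of the $u_i$. Suppose that every strictly increasing chain of resonant flats contained in $\ker u_0$ has at most $h$ members. Let
$$U=\{y\in Y:u_0(y)=1,\ u_i(y)\neq0\text{ for all }i\in T\}.$$
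Then $H_c^a\bigl(U,\bigotimes_{i}\cL_{\chi_i}(u_i)\bigr)=0$ for $a>\nu-1+h$.
\end{lemma}
\begin{proof}
We use induction on $\nu$, the case $\nu=1$ being clear. Let $H=\mathbb{P}(\ker u_0)$, and let $j$ be the inclusion of the affine space $X=\mathbb{P}(Y)\setminus H$ in $\mathbb{P}(Y)$. Put $\mathcal{M}=\bigotimes_i\cL_{\chi_i}(u_i/u_0)$ on $X$, and $\mathcal{C}=(Rj_*\mathcal{M})|_H$. The group in question is the middle term of the exact sequence
$$H^{a-1}(H,\mathcal{C})\longrightarrow H_c^a(X,\mathcal{M})\longrightarrow H^a(X,\mathcal{M}).$$
The last term vanishes for $a>\nu-1$. For a flat $Z$, let $Z^\circ$ be the part of $\mathbb{P}(Z)$ on which $u_i\ne0$ for all $i\in F(Z)$. The sets $Z^\circ\cap H$ stratify $H$, so it suffices to prove that
\begin{equation}\label{stratum}
H_c^a(Z^\circ\cap H,\mathcal{C})=0\qquad\text{for }a>\nu-2+h.
\end{equation}

Assume that $Z^\circ\cap H$ is nonempty. Choose $e\in F(Z)$ and work in the chart $u_e=1$. With $\chi_0=\prod_{i\in T}\chi_i^{-1}$, we have $\mathcal{M}\cong\mathcal{G}\otimes\mathcal{N}$ on the part of the chart where $u_0\ne0$, with
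$$\mathcal{G}=\bigotimes_{i\in F(Z)}\cL_{\chi_i}(u_i),\qquad\mathcal{N}=\cL_{\chi_0}(u_0)\otimes\bigotimes_{i\in T\setminus F(Z)}\cL_{\chi_i}(u_i).$$
The sheaf $\mathcal{G}$ is lisse near $Z^\circ$. Let $Y'=Y/(Z\cap\ker u_0)$. Since $u_e$ is not identically zero on $Z\cap\ker u_0$, the projection from the chart to $Y'$ is a surjective affine map, and so is smooth. The sheaf $\mathcal{N}$ is the pullback of a sheaf $\mathcal{N}'$, given by the same formula, on the open set $j':\{u_0\ne0\}\hookrightarrow Y'$. By smooth base change and the projection formula,
$$\mathcal{C}|_{Z^\circ\cap H}\cong\mathcal{G}\otimes C,$$
where $C$ is the stalk of $Rj'_*\mathcal{N}'$ at the origin, regarded as a constant complex.

Suppose that $\mathbb{G}_m$ acts linearly on $Y'$, preserving $\{u_0\neq0\}$, and that the pullback of $\mathcal{N}'$ under the action map is $\cL_\chi\boxtimes\mathcal{N}'$ with $\chi\ne1$. By smooth base change the same relation holds for $Rj'_*\mathcal{N}'$. Restricting to $\mathbb{G}_m\times\{0\}$ shows that each constant sheaf $H^a(C)$ is isomorphic to its twist by $\cL_\chi$. This forces $C=0$.

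If $Z\not\subseteq\ker u_0$, then $u_0$ is not one of the $u_i$, because $Z^\circ\cap H\ne\emptyset$. Thus $\chi_0\ne1$. In this case $Y'$ is the product of $Y/Z$ and a line with coordinate $u_0$, and scaling that line shows that $C=0$.

If $Z\subseteq\ker u_0$, then scalar multiplication on $Y'=Y/Z$ acts through the character $\prod_{i\in F(Z)}\chi_i^{-1}$. Hence $C=0$ unless $Z$ is resonant. Suppose that it is. By Artin's theorem, $C$ lies in degrees at most $\nu-\dim Z$. Apply the inductive hypothesis to $Z$, with the forms indexed by $F(Z)$ and with $u_e$ in place of $u_0$. A chain of resonant flats in $Z\cap\ker u_e$ can be extended by $Z$, so it has at most $h-1$ members. Therefore $H_c^a(Z^\circ,\mathcal{G})=0$ for $a>\dim Z-2+h$. Adding the two bounds on degrees gives (\ref{stratum}).
\end{proof}

A \textit{ladder} of length $m$ in an indexed family of vectors is a sequence of $m$ disjoint pairs of members such that neither member of any pair lies in the span of the preceding pairs. If the images of some pairs under a linear map form a ladder, then so do the pairs themselves.

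Let $\alpha_i$, $i\in T$, be affine functions on an affine space $\cA$ over $\F_q$. For $F\subseteq T$, let $\rho(F)$ be the rank of the linear parts of the $\alpha_i$, $i\in F$, and let $m(F)$ be the greatest length of a ladder among these linear parts. Call $F$ \textit{concurrent} if the $\alpha_i$, $i\in F$, have a common zero. The empty set is concurrent.

\begin{lemma}\label{charsum}
Suppose that $k\mid q-1$, that $t=|T|\ge1$, and that the $\chi_i$, $i\in T$, are nontrivial characters of order dividing $k$. Let
$$h=\frac14\max\{2|F|-\rho(F)+m(F):F\subseteq T\text{ concurrent}\}.$$
Then
$$\Biggl|\frac1{|\cA|}\sum_{x\in\cA}\prod_{i\in T}\chi_i(\alpha_i(x))\Biggr|\le(16kt)^{5t}\,q^{-(\rho(T)-h)/2}.$$
\end{lemma}
\begin{proof}
If $\prod\chi_i=1$, adjoin the constant function $1$ with any nontrivial character of order dividing $k$. This does not change the sum, the rank $\rho(T)$, or the concurrent sets. Thus assume $\prod\chi_i\ne1$, where now $|T|\le2t$.

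Let $Y$ be the space of $u\in\F_q^T$ for which $\sum u_i\alpha_i$ is constant, and let $u_0(u)$ be that constant. Then $\nu=\dim Y=|T|-\rho(T)$. Expanding each $\chi_i$ in additive characters by means of Gauss sums shows that the left side of the lemma equals
$$q^{-|T|/2}\Biggl|\sum_{u\in Y}\psi(u_0)\prod_{i\in T}\overline\chi_i(u_i)\Biggr|=q^{(1-|T|)/2}\Biggl|\sum_{u\in U(\F_q)}\prod_{i\in T}\overline\chi_i(u_i)\Biggr|,$$
with $U$ as in Lemma \ref{vanish}. For the last equality, sum over each line through the origin: lines in $\ker u_0$ contribute nothing, and each other line contributes a Gauss sum. We may assume that none of $u_0$ and the $u_i$ vanishes identically on $Y$, since otherwise the sum is empty.

The sheaf $\bigotimes\cL_{\overline\chi_i}(u_i)$ is a direct summand of the direct image of the constant sheaf under the covering $z_i^k=u_i$ of $U$. With the $z_i$ and their inverses as coordinates, this covering is defined by at most $4t$ equations of degree at most $k$ in at most $4t$ variables. Katz \cite{Katz} bounds the sum of the compactly supported Betti numbers of the zero set of $r$ polynomials of degree at most $D$ in $n$ variables by $6\cdot2^r(rD+3)^{n+1}$. Here this is at most $(16kt)^{5t}$. By Deligne's theorem \cite{Deligne}, the eigenvalues of Frobenius on $H_c^a$ have absolute value at most $q^{a/2}$. In view of the trace formula and Lemma \ref{vanish}, it remains to show that a chain $Z_1\subsetneq\dots\subsetneq Z_g$ of resonant flats in $\ker u_0$ has $g\le h$.

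Put $F_j=F(Z_j)$, $Z_0=0$, $F_0=\emptyset$ and $F=F_g$. The flat $Z_j$ consists of all $u\in Y$ supported on $F_j$, so $\dim Z_j=|F_j|-\rho(F_j)$. Since $u_0$ vanishes on $Z_g$, no linear combination of the $\alpha_i$, $i\in F$, is a nonzero constant. Thus $F$ is concurrent.

Let $n_j=|F_j\setminus F_{j-1}|$ and $d_j=\dim Z_j/Z_{j-1}\ge1$. The characters indexed by $F_j\setminus F_{j-1}$ are nontrivial and have trivial product, so $n_j\ge2$. Suppose that $n_j=2$ and $d_j=1$. A vector of $Z_j\setminus Z_{j-1}$ then has nonzero entries at both new indices, so the two new linear parts are nonzero multiples of each other modulo the span of those indexed by $F_{j-1}$. As $\rho(F_j)=\rho(F_{j-1})+1$, neither lies in that span. The steps of this kind therefore form a ladder, and there are at most $m(F)$ of them. All other steps have $n_j+d_j\ge4$. Hence
$$4g-m(F)\le\sum_{j=1}^g(n_j+d_j)=2|F|-\rho(F),$$
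and $g\le h$.
\end{proof}

\section{Lemmas Regarding Forms of Equal Degree}

Lemma \ref{charsum} is useful when concurrent sets contain no long ladders. We will arrange this by first fixing the values of the linear forms in a suitable subspace.

Let $(\ell_i)_{i\in\Omega}$ be a finite family in a vector space $E$. For $F\subseteq\Omega$, write $\langle F\rangle$ for the span of the corresponding vectors and $r(F)$ for its dimension. Call the family \textit{sparse} if its members are nonzero and pairwise nonproportional, and $|F|\le2r(F)$ for all $F$. For a subspace $V\subseteq E$, let $r_V(F)=r(F)-\dim(\langle F\rangle\cap V)$ be the rank modulo $V$. Call $F$ \textit{$V$-free} if
\begin{equation}\label{free}
\dim(\langle G\rangle\cap V)<\frac{|G|}{1000}
\end{equation}
for every nonempty $G\subseteq F$.

\begin{lemma}\label{subspace}
Suppose that $(\ell_i)_{i\in\Omega}$ is sparse and $n=\dim E\ge1$. Then there is a proper subspace $V\subsetneq E$ with the following properties.
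\begin{enumerate}
\item If $\ell_i\notin V$ for all $i\in T$, then $|T|\le28\,r_V(T)$.
\item Every ladder in a $V$-free set $F$ has length at most $\frac{26}{27}r(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
It is enough to find a subspace $V_0$ of codimension greater than $n/14$ with the second property. Indeed, choose $V\supseteq V_0$ to maximize
$$|\{i:\ell_i\in V\}|-28\dim V.$$
Since $|\Omega|\le2n$, we have $V\ne E$. Comparison with $V+\langle T\rangle$ gives the first property. The second persists because $V$-free sets are $V_0$-free.

Each pair of a ladder increases the dimension of the span by one or two. Call the pair \textit{simple} in the first case, and call the number of other pairs the \textit{defect} of the ladder. A ladder $G$ of length $m$ and defect $\delta$ has $r(G)=m+\delta$. We will choose $V_0$ so that every nonempty $V_0$-free ladder $G$ has $\delta\ge m/26$, which gives the second property.

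First suppose that all ladders in $\Omega$ have length less than $6n/7$. Choose a ladder, possibly empty, for which the length minus twelve times the defect is greatest, and let $V_0$ be its span. Its defect is at most one twelfth of its length, so $\dim V_0<13n/14$.

Given $G$, consider its simple pairs which do not lie in the span of $V_0$ and the preceding pairs of $G$, and let $m'$ be their number. Neither member of such a pair lies in that span, since the two members are nonzero multiples of each other modulo the preceding pairs. We have $r_{V_0}(G)\le m'+2\delta$. Appending these $m'$ pairs to the chosen ladder therefore gives a ladder whose defect is larger by at most $2\delta$. By maximality $m'\le24\delta$, and so $r_{V_0}(G)\le26\delta$. Now (\ref{free}) gives
$$m-25\delta\le\dim(\langle G\rangle\cap V_0)<\frac{2m}{1000},$$
and hence $\delta\ge m/26$.

Now suppose that there is a ladder of vectors $(y_j,z_j)$, $1\le j\le m_0$, with $m_0\ge6n/7$. Let $\Omega_0$ index the vectors outside it, so that $|\Omega_0|\le2n-2m_0$. Let $I$ be a maximal set for which the $2|I|$ vectors $y_j,z_j$, $j\in I$, are linearly independent. Define
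$$V_0=\begin{cases}\langle\Omega_0\rangle+\operatorname{span}\{y_j,z_j:j\in I\}&\text{if }|I|\le2n/7,\\ \langle\Omega_0\rangle+\operatorname{span}\{y_j:j\notin I\}&\text{if }|I|>2n/7.\end{cases}$$
The dimension of $V_0$ is at most $2n-2m_0+2|I|$ in the first case and $2n-m_0-|I|$ in the second. In both it is at most $6n/7$.

Let $G$ be $V_0$-free. It contains no vector of $V_0$, so it consists of some of the $y_j$ and $z_j$. Let $J$ be the set of $j$ for which it contains both. In the second case clearly $J\subseteq I$. In the first case, the maximality of $I$ shows that the plane spanned by $y_j$ and $z_j$ meets $V_0$ nontrivially for every $j$, and so $J=\emptyset$ by (\ref{free}). In either case $r(G)\ge2|J|$. Also $r(G)\ge|G|-|J|$, because vectors taken from different pairs of a ladder are independent. Thus $r(G)\ge\frac23|G|$. For a ladder $G$ this says that $\delta\ge m/3$.
\end{proof}

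Now assume the hypotheses of Theorem \ref{pattern}. Replacing $k$ by $\gcd(k,q-1)$ does not change $(\F_q^*)^k$, so assume $k\mid q-1$. Put $M=16kN$, so that $q\ge M^{10^5}$. If $E$ is a space of linear forms and $x\in E^*$, we write $\ell(x)$ for the pairing of $\ell\in E$ with $x$.

\begin{lemma}\label{spread}
Let $E$ be a subspace of $\operatorname{span}\{\ell_1,\dots,\ell_N\}$ of dimension $n$. There is a random element $x\in E^*$ such that $\ell_i(x)\in c_i(\F_q^*)^k\cup\{0\}$ for all $\ell_i\in E$, and such that
$$\Pr(x|_D=0)\le(1+1/M)^n\,q^{-(\dim D)/2}$$
for every subspace $D\subseteq E$.
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Note that $(1+1/M)^n\le2$. Apply Lemma \ref{subspace} to the $\ell_i$ lying in $E$ to obtain $V$, and let $b\in V^*$ be the random element given by the inductive hypothesis.

Call $b$ \textit{bad} if it vanishes on $\langle G\rangle\cap V$ for some nonempty $G$ violating (\ref{free}), and \textit{good} otherwise. The probability that $b$ is bad is at most
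$$\sum_{g\ge1}N^g\cdot2q^{-g/2000}\le2\sum_{g\ge1}M^{-49g}\le\frac1{M+1}.$$
Condition on $b$ being good. This multiplies probabilities by at most $1+1/M$.

Fix a good $b$, and let $\cA_b=\{x\in E^*:x|_V=b\}$ and $\Omega_1=\{i:\ell_i\in E\setminus V\}$. Define
$$\Phi(x)=\prod_{i\in\Omega_1}\Biggl(1+\sum_{\chi^k=1,\ \chi\ne1}\overline\chi(c_i)\chi(\ell_i(x))\Biggr).$$
The $i$th factor is $k$ if $\ell_i(x)\in c_i(\F_q^*)^k$, is $1$ if $\ell_i(x)=0$, and is $0$ otherwise. We estimate the mean of $\Phi$ on an affine subspace $\cA\subseteq\cA_b$ of codimension $d\ge0$.

Expand the product, and apply Lemma \ref{charsum} to a term whose nontrivial characters are indexed by $T\subseteq\Omega_1$, where $t=|T|\ge1$. Suppose that $F\subseteq T$ is concurrent on $\cA$. Then $b$ vanishes on $\langle F\rangle\cap V$, so $F$ is $V$-free because $b$ is good. By (\ref{free}) and sparseness, $r(F)\le\frac{500}{499}r_V(F)$. The linear parts on $\cA$ are the images of the $\ell_i$ in a quotient of $E/V$ by a subspace of dimension $d$. Thus $\rho(F)\ge r_V(F)-d$, and $m(F)\le\frac{26}{27}r(F)$ by Lemma \ref{subspace}. It follows that
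$$2|F|-\rho(F)+m(F)\le\left(\frac{134}{27}\cdot\frac{500}{499}-1\right)r_V(F)+d\le3.973\,r_V(T)+d.$$
Since $\rho(T)\ge r_V(T)-d$ and $r_V(T)\ge t/28$, we obtain
$$\frac{\rho(T)-h}2\ge\frac{0.027}{8}\,r_V(T)-\frac58d\ge\frac{t}{10^4}-d.$$

There are at most $M^t$ terms with $|T|=t$. Their total contribution to the mean is therefore at most
$$M^{6t}q^{d-t/10^4}\le M^{-t}q^{d-3t/10^5}$$
in absolute value. This is at most $M^{-t}$ when $t\ge40000d$. For smaller $t$ we use the trivial bound $M^t$. Taking $d=0$, the mean of $\Phi$ on $\cA_b$ is at least $1-\sum_{t\ge1}M^{-t}\ge\frac12$. For $d\ge1$, its mean on $\cA$ is at most $M^{40000d}$.

Given $b$, choose $x\in\cA_b$ with probability proportional to $\Phi(x)$. Then $x$ satisfies the conditions on the values $\ell_i(x)$. For $d\ge1$,
$$\Pr(x\in\cA\mid b)\le2q^{-d}M^{40000d}\le q^{-d/2},$$
and the final bound holds trivially for $d=0$. If $x$ vanishes on $D$, then $b$ vanishes on $D\cap V$. For such a $b$, the condition $x|_D=0$ defines an affine subspace of $\cA_b$ of codimension $\dim D-\dim(D\cap V)$. Hence
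$$\Pr(x|_D=0)\le(1+1/M)^{\dim V+1}q^{-(\dim D)/2},$$
and $\dim V+1\le n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pattern}]
Apply Lemma \ref{spread} to the span $E$ of all the $\ell_i$. The probability that some $\ell_i(x)$ is zero is at most $2Nq^{-1/2}<1$. Since every element of $E^*$ is evaluation at a vector, the theorem follows.
\end{proof}

\begin{lemma}\label{second}
Suppose that (\ref{eq}) is normalized, that all of its forms have degree $k$, and that $q\ge(16ks)^{10^5}$. Then (\ref{eq}) has a nonsingular zero.
\end{lemma}
\begin{proof}
Let $\ell_1,\dots,\ell_s$ be the coordinate functions on the kernel $L\subseteq\F_q^s$ of the matrix $(a_{ji})$, which has rank $R$. The linear relations among the $\ell_i$, $i\in T$, correspond to the elements of $\Lambda(T)$, so $r(T)=|T|-\dim\Lambda(T)$. By normalization, $r(T)\ge|T|/2$ for all $T$, and $r(T)=|T|$ when $|T|\le2$. By Theorem \ref{pattern}, $L$ contains a vector $(x_1^k,\dots,x_s^k)$ with every $x_i\ne0$. The Jacobian matrix $(ka_{ji}x_i^{k-1})$ has rank $R$ at this zero.
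\end{proof}

We can now complete the proof of Theorem \ref{theo}. The first part follows from Lemmas \ref{norm} and \ref{first}, and the third from Lemmas \ref{norm} and \ref{third}. For the second, take $s=2Rk+1$. Then $16ks\le40k^2R\le(kR)^8$, and Lemmas \ref{norm} and \ref{second} apply.

For the statement about equality we use the standard example (cf.\ \cite{W3}). If $\gcd(k_j,q-1)>1$, there is a unit $c_j\in\mathcal{O}$ whose residue is not a $k_j$th power. Consider the following system in $2(k_1+\dots+k_R)$ variables:
$$f_j=\sum_{i=0}^{k_j-1}\pi^i\bigl(x_{ji}^{k_j}-c_jy_{ji}^{k_j}\bigr)\qquad(1\le j\le R).$$
Unless $x_{ji}=y_{ji}=0$, the $i$th summand of $f_j$ is nonzero and has valuation congruent to $i$ modulo $k_j$. The nonzero summands thus have distinct valuations, and the system has no nontrivial zero.

Finally, we show that the bound on $q$ in Theorem \ref{pattern} must grow with $N$. Suppose that $\gcd(k,q-1)>1$, and take the $N=q(q+1)$ linear forms
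$$z_{ab}-y_a,\qquad z_{ab}-y_b\qquad(1\le a<b\le q+1).$$
They are pairwise nonproportional and are the union of two independent families, so they are sparse. Prescribe different power residue classes for the two forms of each pair. A solution would have $y_a\ne y_b$ for all $a<b$, which is impossible in $\F_q$.

\end{document}
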